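\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\kk}{\mathbf k}
\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\ob}{\mathrm{ob}}
\newtheorem{theorem}{Theorem}[section]
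\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[The main conjecture over arbitrary finite extensions]{The split prime main conjecture for arbitrary finite extensions of imaginary quadratic fields and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be an imaginary quadratic field and $p$ a prime that splits in $K$, where $p=2$ is allowed. We prove the split prime main conjecture for abelian extensions of an \emph{arbitrary} finite extension $F$ of $K$, equivariantly and in any number of variables. For every CM field $K$, every ordinary prime $p$ and every finite extension $L/K$, we prove that the corresponding Iwasawa module $X$ is torsion and that the $p$-adic zeta function of $L$ generates its characteristic ideal. No hypothesis on $\mu$-invariants or on $p$-adic regulators is made.
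\end{abstract}
\maketitle
\noindent key words: $p$-adic $L$-functions, Eisenstein classes, regulators, Iwasawa main conjecture.

\section{Introduction}
Let $p$ be any prime and fix an isomorphism $\CC\cong\CC_p$. Let $K$ be a CM field with a $p$-ordinary CM type $\Phi$. This means that the set $\Sigma$ of $p$-adic primes induced by $\Phi$ is disjoint from its conjugate $\overline\Sigma$. The basic example is an imaginary quadratic field in which $p=\mathfrak p\overline{\mathfrak p}$ splits, with $\Sigma=\{\mathfrak p\}$.

Let $F/K$ be any finite extension. We use the same letter for a set of primes or embeddings and for its lift to an extension. Put $d=[F:\Q]/2$ and $N_\Phi=\prod_{\sigma\in\Phi}\sigma$. A Hecke character $\psi$ of $F$ has \emph{type $k$} if $\psi((\alpha))=N_\Phi(\alpha)^k$ for all $\alpha$ congruent to $1$ modulo some ideal. We regard it as a $p$-adic character of $G_F$, with $\psi(\sigma_v)=\psi(v)$ for the arithmetic Frobenius $\sigma_v$. All characters of $K$ of type $1$ have the same logarithm $\ell\colon G_K\to\Q_p$. It cuts out a $\Z_p$-extension $K_\infty/K$ unramified outside $\Sigma$.

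Let $L/F$ be a finite abelian extension and $L_\infty=LK_\infty$. Let $X$ be the Galois group of the maximal abelian pro-$p$ extension of $L_\infty$ unramified outside $\Sigma$. Write $\Gal(L_\infty/F)=H\times\Gamma'$ with $H$ finite and $\Gamma'\cong\Z_p$. For a character $\chi$ of $H$ put $X_\chi=X\otimes_{\Z_p[H]}\Z_p[\chi]$. The $p$-adic $L$-function $L_\Sigma(\chi)$ (Definition \ref{def:L}) lies in $\D[[\Gamma']]$. Here $\D$ is the ring of integers of a sufficiently large finite extension of the completion of $\Q_p^{\rm nr}$, and we extend all ideals to $\D$.

\begin{theorem}\label{main}
Let $K$ be imaginary quadratic and $p$ any split prime. For every finite extension $F/K$, every finite abelian extension $L/F$ and every $\chi$, the module $X_\chi$ is torsion and
\[\Char(X_\chi)=(L_\Sigma(\chi)).\]
\end{theorem}

The case $F=K$, $p=2$ is M\"uller's main theorem, in the form of \cite[Theorem 1.2]{Mu}.

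We deduce Theorem \ref{main} from an equivariant statement. Call a pair $(\F/F,S)$ \emph{admissible} if $S$ is a non-empty finite set of primes disjoint from $\Sigma$, and $\F\supset FK_\infty$ is an abelian extension of $F$, unramified outside $S\cup\Sigma$, whose group $G$ has an open pro-$p$ subgroup. Let $D_v\subset G$ be the decomposition groups. Let $X_S$ be the Galois group of the maximal abelian pro-$p$ extension of $\F$ that is unramified outside $\Sigma$ and split at $S$. Relative Galois cohomology provides a module $Y_S$ over $\Lambda=\Z_p[[G]]$ and an exact sequence
\begin{equation}\label{XY}
0\to X_S\to Y_S\to\bigoplus_{v\in S}\Z_p[[G/D_v]]\to\Z_p\to0
\end{equation}
(see Section 4). Let $\zeta_S$ be the $S$-imprimitive $p$-adic $L$-function of $\F/F$ (Theorem \ref{interpolation}). For $a\in\widehat\Z^\times$ let $x\mapsto x^{[a]}$ be the automorphism of $\Lambda$ induced by $g\mapsto g^a$.

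\begin{theorem}\label{equivariant}
For every CM field $K$ with a $p$-ordinary type $\Phi$ there is $a\in\widehat\Z^\times$ with the following properties.
\begin{itemize}
\item[i)] For every finite $F/K$ and every admissible $(\F/F,S)$, the element $\zeta_S$ lies in $\D[[G]]$ and generates $\Fitt_\Lambda(Y_S)^{[a]}\D[[G]]$.
\item[ii)] The $p$-component of $a$ is $1$.
\item[iii)] If $K$ is imaginary quadratic, then $a=1$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{CM}
For every CM field $K$ with a $p$-ordinary type, $X$ is torsion, and $\Char(X_\chi)=(L_\Sigma(\chi))$ for all $\chi$ of $p$-power order. In particular, taking $F=L$, the main conjecture holds for the module $X$ of every finite extension $L/K$.
\end{corollary}

The full main conjecture for $[K:\Q]>2$ amounts to $a=1$. We do not prove this for the components of $a$ away from $p$.

For $F=K$ imaginary quadratic the conjecture was proved, in increasing generality, by Rubin \cite{Ru}, Bley \cite{Bl}, Vigui\'e \cite{Vi}, Kezuka \cite{Ke} and M\"uller \cite{Mu}. Equivariant and two-variable forms are due to Johnson-Leung and Kings \cite{JK}, Bullach and Hofer \cite{BH}, and Bullach and Burns \cite{BB}. These proofs use elliptic units and therefore concern abelian extensions of $K$. Choi, Kezuka and Li \cite{CKL} showed that $X$ is torsion for certain non-abelian extensions. For CM fields and odd $p$ there are anticyclotomic results of Hida and Tilouine \cite{HT,Hi} and a divisibility of Hsieh \cite{Hs}, under further hypotheses. The $p$-adic $L$-functions for general $F$ were constructed by Colmez and Schneps \cite{CS} in special cases and by Kings and Sprang \cite{KS} in general.

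No Euler system of units is known over a general $F$, and our proof uses a class number formula instead. In Section 2 we construct $\zeta_S$ from a variant of the equivariant coherent class of \cite{KS}. We differentiate it at auxiliary primes, using the cocycles of Spie\ss\ and Dasgupta--Spie\ss\ \cite{Sp,DS}. At the trivial character the derivative is a regulator, in analogy with Colmez's residue formula \cite{Co} and Gross's refined class number formula \cite{Gr}. In Section 3 we choose the auxiliary primes so that the $\chi$-components of this regulator are distinct irreducible polynomials. Unique factorization then separates the characters, up to the exponent $a$. Section 4 deduces the theorems. The known case $F=K$ is used only to prove iii).

\section{$p$-adic measures}
For a character $\psi$ of $G_F$, let $\psi_v$ be its composite with the local reciprocity map, which sends uniformizers to $\sigma_v$. Let $\kappa$ be the cyclotomic character. For $v\mid p$, the value $\kappa_v(y)$ is the inverse of the unit part of $N_{F_v/\Q_p}(y)$. We put $\kappa_\Sigma=\prod_{v\in\Sigma}\kappa_v$ and $\Gamma_F=\Gal(FK_\infty/F)$. For a field $M$ we put $M^\dagger=MK_\infty(\mu_{p^\infty})$.

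If $\alpha$ generates a positive power of $v\notin\Sigma$, then $N_\Phi(\alpha)$ has complex absolute value greater than $1$. Hence $\ell(\sigma_v)\neq0$. The same holds for $\overline\Sigma$ and $\log\kappa-\ell$. So every $v\mid p$ has a decomposition group of rank $2$ in $F^\dagger/F$.

\subsection{The Eisenstein class}
Let $w_F=|\mu(F)|$ and fix a prime $\fc\nmid pw_F$ of $F$. The group $\Pi=F^\times\cap(1+\fc\OO_\fc)$ is torsion-free. A \emph{lattice} is a fractional ideal of $F$ prime to $\fc$.

By the theory of complex multiplication, $\CC^\Phi/\OO_K$ comes from an abelian scheme $\A_0$ over $\D$ with an action of $\OO_K$. For a lattice $\fb$ put $\A_\fb=\fb\otimes_{\OO_K}\A_0$, so that $\A_\fb(\CC)=\CC^d/\fb$ with coordinates $z_\sigma$. Let $\omega$ be the sheaf of relative $d$-forms. For $\fb'\subset\fb$ the isogeny $\A_{\fb'}\to\A_\fb$ has a trace map on $\omega$, which is locally split surjective. Each $\alpha\in\Pi$ gives an isomorphism $\A_\fb\cong\A_{\alpha\fb}$.

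Since $\Phi$ is ordinary, the torsion of order prime to $\Sigma$ is \'etale and the formal group of $\A_\fb$ is a formal torus. Fix a character $\mathbf e$ of $\Q_p$ with kernel $\Z_p$, and extend it to $F_\Sigma=\prod_{v\in\Sigma}F_v$ by the trace. The character group of the torus is the annihilator $T_\fb\subset F_\Sigma$ of $\fb_\Sigma$. The character $q^x$ attached to $x\in T_\fb$ has the value $\mathbf e(xb)$ at the torsion point $b\in F_\Sigma/\fb_\Sigma$. The coordinate ring $R_\fb=\D[[T_\fb]]$ is the ring of measures on $T_\fb$.

Fix a $\Z_p$-basis $e_1,\dots,e_d$ of $\OO_\Sigma$. Choose a basis $(e_i')$ of $T_\fb$ whose determinant with respect to $(e_i)$ is a power of $p$. Identify a measure $\mu$ with the form $\mu\cdot\bigwedge_i d\log q^{e_i'}$. Then the trace becomes restriction of measures. So the projective limit of the modules $\omega(\Spec R_\fb)$ is
\[\mathcal M=\Hom(C_c^\infty(F_\Sigma,\Z),\D),\qquad(\alpha\mu)(f)=\kappa_\Sigma(\alpha)\int f(x/\alpha)\,d\mu(x).\]

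The Cousin complex of a vector bundle on a regular scheme is a flasque resolution \cite[IV.2]{Ha}. It is compatible with flat pull-back and finite flat push-forward. Take its global sections for $\omega$ on $\A_\fb$ and on $\Spec R_\fb$, and let $\mathcal C$ and $\widehat{\mathcal C}$ be the projective limits under the traces. These are complexes of $\Pi$-modules. The transition maps are surjective, so $\widehat{\mathcal C}$ is a resolution of $\mathcal M$. By duality the trace of an integer $m$ acts on $H^j(\A_\fb,\omega)$ as $m^{d-j}$. Taking $m=p$, we see that $\mathcal C$ has cohomology only in degree $d$, where it is $\D$.

A non-zero element $\rho\in\fc^{-1}\OO_\fc/\OO_\fc$ gives a torsion section of every $\A_\fb$. The cycle classes of $0$ and $\rho$ define $\Pi$-invariant cocycles $\delta_0,\delta_\rho\in\mathcal C^d$ with the same cohomology class. Hence there is a $(d-1)$-cochain $\mathbf E$ in the total complex $C^\bullet(\Pi,\mathcal C)$, unique up to coboundaries, with
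\[d\mathbf E=\delta_0-\delta_\rho.\]
Let $\delta\in\widehat{\mathcal C}^d$ be the cycle class of the zero section, and $\ob\in H^d(\Pi,\mathcal M)$ the class it defines.

Let $\mathcal S$ be the free abelian group of $\Z$-valued Schwartz functions on $\prod'_{v\notin\Sigma\cup\{\fc\}}F_v$ (finite primes only). Let $\mathcal S^0$ be the subgroup of functions vanishing at $0$. If $\phi\in\mathcal S$ is invariant under $\fb$, it is a function on the torsion sections $x$ of $\A_\fb$ of order prime to $\Sigma\fc$. Pull back along the translations $x\colon\Spec R_\fb\to\A_\fb$ and add with the weights $\phi(x)$. By flat base change this defines an equivariant chain map
\[\mathrm{ev}\colon\mathcal C\to\Hom(\mathcal S,\widehat{\mathcal C}).\]
Distinct \'etale torsion sections are disjoint, so $\mathrm{ev}(\delta_0-\delta_\rho)(\phi)=\phi(0)\delta$. Therefore $\mathrm{ev}(\mathbf E)$ defines a class
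\begin{equation}\label{stokes}
\Eis\in H^{d-1}(\Pi,\Hom(\mathcal S^0,\mathcal M))\quad\text{with}\quad\partial\,\Eis=\pm\ob,
\end{equation}
where $\partial$ is the connecting map of $0\to\mathcal S^0\to\mathcal S\to\Z\to0$.

The next two lemmas compute $\ob$ and $\mathbf E$. Write $\log x=\sum\log_i(x)e_i$ for $x\in\OO_\Sigma^\times$. Put $\vol=\prod_{v\in\Sigma}(1-1/\N v)$.

\begin{lemma}\label{local}
Let $E\subset\Pi\cap\OO_\Sigma^\times$ be finitely generated. The functional $\mu\mapsto\int_{\OO_\Sigma^\times}N_\Phi(x)^{-1}d\mu$ maps $\ob$ to $\pm\vol\cdot\log_1\cup\dots\cup\log_d\in H^d(E,\D)$.
\end{lemma}
\begin{proof}
The group $H^d(E,\D)$ is torsion-free, so we may work over $\D'=\D[1/p]$. Choose $\fb$ with $T:=T_\fb=\OO_\Sigma$. Let $\mathfrak z$ be the augmentation ideal of $R_\fb$, and $B$ the ring of rigid functions on the generic fibre, which is an open polydisc. By Amice's theorem \cite[\S2]{ST}, $B$ is dual to the space of locally analytic functions on $T$. Multiplication by $\xi_i=\log q^{e_i}$ is transposed to $\partial/\partial x_i$. So the dual of the locally analytic de Rham complex of $T$ is the Koszul complex
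\[\mathcal K=\bigl[B\otimes\textstyle\bigwedge^dT\to\dots\to B\bigr]\]
of $\xi_1,\dots,\xi_d$. We place it in degrees $0,\dots,d$. Its first term is $B\otimes\omega$.

The map $\xi$ is \'etale, its zeros are the torsion points, and the polydisc is quasi-Stein. Hence the only cohomology of $\mathcal K$ is $B/(\xi)$, the ring of functions on the torsion points. Let $h\in B/(\xi)$ be the characteristic function of the origin. On locally constant functions it is the Haar distribution of mass $1$. It is invariant and killed by $\mathfrak z$, so
\[h\in H^d(R\Gamma_{\mathfrak z}\mathcal K)^E=H^d(E,R\Gamma_{\mathfrak z}\mathcal K).\]
The $\xi_i$ are coordinates at the origin. So the projection $\mathcal K\to B\otimes\omega$ sends $h$ to $\pm\delta$ in $H^d_{\mathfrak z}(B\otimes\omega)^E=H^d(E,R\Gamma_{\mathfrak z}(B\otimes\omega))$. Forgetting supports, it sends $h\in H^d(E,\mathcal K)$ to $\pm\ob$.

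Our functional is the pairing with the form $N_\Phi(x)^{-1}dx=d\log_1\wedge\dots\wedge d\log_d$ on $\OO_\Sigma^\times$. This form spans the top term of the $E$-stable subcomplex
\[1_{\OO_\Sigma^\times}\cdot\bigotimes_i\bigl[\D'\oplus\D'\log_i\to\D'\,d\log_i\bigr]\]
of the de Rham complex. The subcomplex resolves $\D'1_{\OO_\Sigma^\times}$, and its Yoneda class is $\pm\log_1\cup\dots\cup\log_d$. Since $h(1_{\OO_\Sigma^\times})=\vol$, the lemma follows.
\end{proof}

\begin{lemma}\label{complex}
Let $x\in F/\fb$ be different from $0$ and $\rho$. Let $E\subset\OO_F^\times\cap\Pi$ be a subgroup of finite index that fixes $x$ and has $N_\Phi(E)=1$. Let $\mathbf E_\fb\in H^{d-1}(\A_\fb\setminus\{0,\rho\},E;\omega)$ be the equivariant class given by $\mathbf E$. For $k\ge3$ put $\nabla=\prod_\sigma(\partial/\partial z_\sigma)^{k-1}$ and $c_k=((-1)^{k-1}(k-1)!)^d$. Then
\[\frac{\nabla\mathbf E_\fb}{dz}(x)\cap[E]=\pm c_k\Bigl(\sum_{y\in(x+\fb)/E}N_\Phi(y)^{-k}-\sum_{y\in(x-\rho+\fb)/E}N_\Phi(y)^{-k}\Bigr).\]
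The sign depends only on the orientation of the fundamental class $[E]$.
\end{lemma}
\begin{proof}
We work over $\CC$. Let $\mathcal H=\{h\in\mathbb R_{>0}^d:\prod h_\sigma=1\}$, on which $\varepsilon\in E$ acts by $(|\sigma\varepsilon|^{-2})_\sigma$. Equivariant cohomology is computed by invariant forms on the product with $\mathcal H$, with differential $\overline\partial+d_{\mathcal H}$.

The functions $s_\sigma=h_\sigma|z_\sigma|^2/\sum_\tau h_\tau|z_\tau|^2$ define an invariant map $s$ from $(\CC^d\setminus0)\times\mathcal H$ to the standard simplex. Choose a partition of unity $(\theta_\sigma)$ on the simplex with $\theta_\sigma=0$ near the face $s_\sigma=0$. The form $\nu=(d-1)!\,d\theta_2\wedge\dots\wedge d\theta_d$ has compact support in the interior and integral $1$. Put
\[\eta=s^*\nu\wedge dz/\textstyle\prod z_\sigma^k.\]
This form is smooth, closed and invariant. For fixed $h$ it is, up to sign, the Dolbeault form of the \v Cech cocycle $dz/\prod z_\sigma^k$ for the cover $\{z_\sigma\ne0\}$. The form $\eta$ and its derivatives are $O(|z|^{-dk})$, locally uniformly in $h$. So $\sum_{y\in\fb}(\eta(z+y)-\eta(z-\rho+y))$ converges. It defines a class $\mathbf E'$ such that $\nabla\mathbf E_\fb\mp c_k\mathbf E'$ has no residues. This difference therefore comes from $H^{d-1}(\A_\fb,E;\omega)$.

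Let $m>1$ be an integer in $\Pi$. Since $\Pi$ is commutative, the trace $[m]_*$ fixes $\mathbf E_\fb$. So it acts on $\nabla\mathbf E_\fb$ as $m^{d(k-1)}$. It acts on $\mathbf E'$ in the same way, by the homogeneity of $\eta$. Its eigenvalues on $H^{d-1}(\A_\fb,E;\omega)$ are among $1,m,\dots,m^d$. Hence the difference is zero.

Finally, restrict $\mathbf E'$ to $\{x\}\times\mathcal H$ and unfold the integral over $\mathcal H/E$. For $y\in F^\times$ the map $s(y,\cdot)$ is a diffeomorphism onto the open simplex, which gives the formula.
\end{proof}

\subsection{The measure and its derivatives}
For a finite set $W$ of primes not containing $\fc$, let $I^W$ be the group of lattices prime to $W$. The group $\Pi$ acts on $I^W$ with a finite number $h_{W,\fc}$ of orbits. The stabilizer is $E_W=\OO_{F,W}^\times\cap\Pi\cong\Z^{d-1+|W|}$. The sum of the fundamental classes over the orbits is an element
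\[\vartheta_W\in H_{d-1+|W|}(\Pi,\Z[I^W]),\]
invariant under translation by $I^W$. For $v\notin W$ identify $\Z[v^\Z]$ with $C_c(F_v^\times/\OO_v^\times,\Z)$, and let $o_v$ be the cocycle $\alpha\mapsto1_{\alpha\OO_v}-1_{\OO_v}$. Writing $E_{W\cup\{v\}}=E_W\times\alpha^\Z$, one finds $o_v\cap\vartheta_{W\cup\{v\}}=\pm\vartheta_W$. We choose orientations so that $(\bigcup_{v\in W}o_v)\cap\vartheta_W=\vartheta_\emptyset$.

Let $R$ be a $\D/p^j$-algebra. We use the following spaces of functions on $F_v^\times$, with the action $(\alpha g)(y)=g(y/\alpha)$:
\[M_v=C_c^\infty(F_v,R)\ \ (v\notin\Sigma),\qquad M_v=C_c^\infty(F_v^\times,R)+R\,\kappa_v1_{F_v\setminus\OO_v}\ \ (v\in\Sigma).\]
The formula $\langle\mu,g\rangle=\int g(x^{-1})\kappa_\Sigma(x)\,d\mu(x)$ defines a $\Pi$-invariant pairing between $\mathcal M$ and $M_\Sigma=\bigotimes_{v\in\Sigma}M_v$. So $\Eis$ pairs with $H_{d-1}(\Pi,\mathcal S^0\otimes M_\Sigma)$.

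Let $S\neq\emptyset$, $V$, $\Sigma$ and $\{\fc\}$ be disjoint, and put $W=S\cup V\cup\Sigma$. Let $\psi\colon G_F\to R^\times$ be a locally constant character, unramified outside $S\cup\Sigma$, with $\psi_v=1$ for $v\in V$. Let $\lambda_v\colon F_v^\times\to R$ be locally constant homomorphisms for $v\in V$.

Twist the action on each $M_v$ by setting $\alpha*g=\psi_v(\alpha)\,\alpha g$. This does not change the action of $\Pi$ on the tensor product over all $v\ne\fc$. Write $\partial g$ for the cocycle $\alpha\mapsto\alpha*g-g$, and put
\[c_v=\partial(\psi_v1_{\OO_v})\quad(v\in S\cup\Sigma),\qquad c_v=\partial(\lambda_v1_{\OO_v})\quad(v\in V).\]
The first cocycle takes values in $C_c^\infty(F_v^\times,R)$. The second takes values in $M_v$, and $c_v(\alpha)(0)=-\lambda_v(\alpha)$. Let $j_\psi$ be the equivariant map $\fb\mapsto\psi(\fb)\bigotimes_{v\notin W\cup\{\fc\}}1_{\fb_v}$ on $\Z[I^W]$. We define
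\[\LL_{S,V}(\psi;\lambda)=\Bigl\langle\Eis,\Bigl(\bigcup_{v\in W}c_v\Bigr)\cap j_\psi\vartheta_W\Bigr\rangle\in R.\]
This is linear in each $\lambda_v$ and compatible with change of $R$.

\begin{proposition}\label{rules}
\begin{itemize}
\item[a)] For $q\notin W\cup\{\fc\}$ one has $\LL_{S\cup\{q\},V}=(1-\psi(\sigma_q)^{-1})\LL_{S,V}$.
\item[b)] If $\lambda_v=\ord_v$, then $\LL_{S,V}=\LL_{S,V\setminus\{v\}}$.
\item[c)] Let $\tilde R$ be a truncated polynomial ring over $R$, and $J$ the ideal of the variables. Let $\tilde\psi\equiv\psi\bmod J$ be a character unramified outside $W$. Suppose that $\tilde\psi_v\equiv1+\lambda_v\bmod J^2$ for $v\in V$, with $\lambda_v$ linear in the variables. Then
\[\LL_{S\cup V,\emptyset}(\tilde\psi)\equiv\LL_{S,V}(\psi;\lambda)\bmod J^{|V|+1}.\]
\item[d)] If $\psi_v=\kappa_v$ for some $v\in\Sigma$, then $\LL_{S,V}(\psi;\lambda)=0$.
\item[e)] Let $S=\{v_1\}$ and $U=S\cup V$, and let the $\lambda_v$ take values in $\Z/p^j$. Lift them to homomorphisms $E_U\to\Z_p$, and let $(\varepsilon_m)$ be a basis of $E_U$. Then
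\[\LL_{S,V}(1;\lambda)=\pm h_{U,\fc}\cdot\vol\cdot\det\bigl(\log_i\varepsilon_m\mid\lambda_v(\varepsilon_m)\bigr).\]
\end{itemize}
\end{proposition}
\begin{proof}
a) The cocycle $c_q$ is the image of $o_q$ under $q^n\mapsto j_\psi(q^n)-\psi(q)^{-1}j_\psi(q^{n+1})$. Now use that $\vartheta_W$ is invariant under translation.

b) In the same way, $\partial(\ord_v1_{\OO_v})$ is the image of $o_v$ under $v^n\mapsto j_\psi(v^{n+1})$.

c) For $v\in V$ we have $1_{\OO_v}\in M_v$. So $\partial(\tilde\psi_v1_{\OO_v})$ is cohomologous in $M_v$ to $\partial((\tilde\psi_v-1)1_{\OO_v})$. The latter takes values in $JM_v$ and is congruent to $\partial(\lambda_v1_{\OO_v})$ modulo $J^2$.

d) In this case $c_v=-\partial(\kappa_v1_{F_v\setminus\OO_v})$ is a coboundary in $M_v$.

e) Up to sign, the cap product with $c_{v_1}$ is the connecting map of
\[0\to C_c^\infty(F_{v_1}^\times,R)\to M_{v_1}\to R\to0.\]
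After tensoring with the other $M_v$, this sequence maps to $0\to\mathcal S^0\otimes M_\Sigma\to\mathcal S\otimes M_\Sigma\to M_\Sigma\to0$. By \eqref{stokes} we may therefore drop $c_{v_1}$, replace $\Eis$ by $\pm\ob$, and evaluate all functions outside $\Sigma$ at $0$. This replaces $c_v$ by $-\lambda_v$ for $v\in V$. The cocycles at $\Sigma$ turn $\vartheta_W$ into $\pm\vartheta_U$. Choosing orbit representatives prime to $\Sigma$, we obtain $h_{U,\fc}$ copies of $[E_U]\otimes1_{\OO_\Sigma^\times}$. Now apply Lemma \ref{local}.
\end{proof}

For $\psi$ of type $k$ let $\psi_v^\circ$ be the smooth local components of the id\`ele class character. Thus $\psi_v^\circ=\psi_vN_{F_v/\Q_p}^k$ for $v\in\Sigma$, and $\psi_v^\circ=\psi_v$ otherwise. Let $\hat f(b)=\int f(x)\mathbf e(-bx)dx$ for the self-dual measure. Tate's local factor $\gamma_v(\psi)$ is defined by
\[\int\hat f\,(\psi_v^\circ)^{-1}d^\times x=\gamma_v(\psi)\int f\,\psi_v^\circ\,|x|\,d^\times x.\]

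\begin{theorem}\label{interpolation}
There is a period ratio $\Omega\ne0$, independent of $F$, with the following property. For every admissible $(\F/F,S)$ there is a unique $\zeta_S$ in the total ring of fractions of $\D[[G]]$ such that $(\N\fc-\sigma_\fc)\zeta_S\in\D[[G]]$ for all $\fc\notin S$, and
\[\psi(\zeta_S)=(k-1)!^d\,\Omega^{-k[F:K]}\prod_{v\in\Sigma}\gamma_v(\psi)\cdot L_{S\cup\Sigma}(\psi^{-1},0)\]
for all characters $\psi$ of $G$ of type $k\ge3$. It is not a zero divisor. After multiplying $\Eis$ by a unit of $\D$, one has $\LL_{S,\emptyset}(\psi)=\psi((\N\fc-\sigma_\fc)\zeta_S)$ for all $\psi\colon G\to R^\times$.
\end{theorem}
\begin{proof}
The values of $\LL_{S,\emptyset}$ at the tautological characters of the finite quotients of $G$ define an element $\zeta^\fc\in\D[[G]]$. Let $\psi$ have type $k\ge3$. Let $\fb$ run through representatives of $I^\emptyset/\Pi$ prime to $S\cup\Sigma$. Then $\psi(\zeta^\fc)$ is the sum of the pairings of $\Eis$ with
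\[[E_\emptyset]\otimes j_\psi(\fb)\otimes\bigotimes_{v\in S\cup\Sigma}\psi_v1_{\OO_v^\times}.\]
At $\Sigma$ this means integrating $f(x)N_\Phi(x)^{k-1}$, where $f=(\psi_\Sigma^\circ)^{-1}1_{\OO_\Sigma^\times}$.

By $\OO_F$-linearity, $d\log q^x=\sum_\sigma\sigma(x)\Omega_\sigma dz_\sigma$ with constants $\Omega_\sigma\neq0$. As $\A_\fb=\fb\otimes\A_0$, they depend only on $\sigma|_K$. Put $\Omega=\prod(-\Omega_\sigma)$, the product being over the type of $K$. If the form $g\,dz$ corresponds to the measure $\mu$, then Fourier inversion on $T_\fb$ gives
\[\int fN_\Phi^{k-1}d\mu=u_0\prod_\sigma\Omega_\sigma^{-k}\sum_{b\in F_\Sigma/\fb_\Sigma}\hat f(b)\,(\nabla g)(b).\]
Here $u_0=\det(\sigma e_i)^{-1}\,|\det(\sigma e_i)|_p^{-1}$ is a unit.

Pass to a subgroup of finite index in $E_\emptyset$ and apply Lemma \ref{complex}. Up to the constant $\pm u_0$, we obtain $(k-1)!^d\Omega^{-k[F:K]}$ times a sum over $\fb$ and over $y\in F^\times/E_\emptyset$. We have $N_\Phi(y)^{-k}=\prod_v\psi_v^\circ(y)^{-1}$. So this sum is the product of the local integrals $\int\phi_v(\psi_v^\circ)^{-1}d^\times y$, where $1+\fc\OO_\fc$ and the groups $\OO_v^\times$ for $v\neq\fc$ have volume $1$. The functions and their integrals are:
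\[
\begin{array}{l|l|l}
v\in S&\psi_v1_{\OO_v^\times}&1\\
v\in\Sigma&\hat f_v&\gamma_v(\psi)\\
v=\fc&1_{\OO_\fc}-1_{-\rho+\OO_\fc}&(\N\fc-\psi(\fc))(1-\psi(\fc)^{-1})^{-1}\\
\text{other }v&1_{\OO_v}&(1-\psi(v)^{-1})^{-1}.
\end{array}
\]
After rescaling, $\zeta_S=\zeta^\fc/(\N\fc-\sigma_\fc)$ has the stated values. They are non-zero because $k\ge3$. The twists of one such $\psi$ by all characters of finite order determine a measure, and they meet every component of $\Spec\D[[G]]$. This gives the remaining claims, including the independence of $\fc$.
\end{proof}

We rescale $\Eis$ accordingly, so that Proposition \ref{rules} e) holds up to a fixed unit.

\begin{corollary}\label{artin}
Let $\chi_i$ be characters of finite order of finite extensions $F_i/F$, with $\sum n_i\Ind_{F_i}^F\chi_i=0$. Let $(\F/F,S)$ be admissible, with all these data unramified outside $S\cup\Sigma$. Let $\psi\colon G_F\to G\subset\D[[G]]^\times$ be the tautological character. Then $\prod_i(\chi_i\psi)(\zeta_{F_i,S})^{n_i}$ is a root of unity independent of $\F$ and $S$.
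\end{corollary}
\begin{proof}
Degrees and Euler factors are inductive. So are the factors $\gamma_v$, up to Langlands' constants \cite[\S3.4]{Ta}. These are roots of unity depending only on the local extensions. Now use Theorem \ref{interpolation}.
\end{proof}

\begin{definition}\label{def:L}
Let $\F=L_\infty$ and let $\gamma$ generate $\Gamma'$. Extend a character $\chi$ of $H$ to $\chi\colon\D[[G]]\to\D[[\Gamma']]$. Put $\delta_\chi=1$ if $\chi=1$, and $\delta_\chi=0$ otherwise. We set
\[L_\Sigma(\chi)=(\gamma-1)^{\delta_\chi}\chi(\zeta_S)\prod_{v\in S,\ \chi\text{ unramified at }v}\chi(1-\sigma_v^{-1})^{-1}.\]
\end{definition}

\section{Auxiliary primes and regulators}
Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. Limits in $n$ and the words ``almost all $n$'' refer to $\mathcal U$. The ring $\D^\sharp=\varprojlim_j\prod_{\mathcal U}\D/p^j$ is a complete discrete valuation ring containing $\D$. Let $\kk$ be an algebraic closure of its fraction field. We write $\doteq$ for equality up to a factor in $\kk^\times$. For modules $M_n$ over $\Z_p$ or $\Lambda$ with a bounded number of generators, put
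\[\Lim M_n=\varprojlim_{\mathfrak a}\prod\nolimits_{\mathcal U}M_n/\mathfrak aM_n,\]
where $\mathfrak a$ runs over the open ideals. This functor is right exact.

Following Sweeting \cite{Sw}, an \emph{ultraprime} is a sequence $v=(v_n)$ of primes of $F$, up to equality for almost all $n$.

\begin{definition}
Let $M/F$ be Galois. An \emph{$M$-frame} is a finite set $V$ of ultraprimes with the following property: in each finite subextension of $M^\dagger/F$, the primes of $V_n=\{v_n:v\in V\}$ split completely for almost all $n$.
\end{definition}

For $v$ in a frame we have $\N v_n\to1$ in $\Z_p$. So $H_v=\varprojlim_j\prod_{\mathcal U}F_{v_n}^\times/p^j$ is free of rank $2$ over $\Z_p$. Uniformizers and generators of the roots of unity give a basis $\varphi_v,\tau_v$. We describe a linear form $\lambda_v$ on $H_v$ by the variables
\[x_v=\lambda_v(\varphi_v),\qquad t_v=\lambda_v(\tau_v),\]
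so that $\ord_v=(1,0)$. Over an intermediate field of $M/F$, the primes above $V$ form a frame. \emph{On the diagonal} means that we put $\lambda_w=\lambda_v$ for $w\mid v$.

For an admissible $(\F/F,S)$ and an $\F$-frame $V$, the limit of the $\LL_{S,V_n}$ is a polynomial
\[\LL_{S,V}\in\D^\sharp[[G]][x,t],\]
linear in each pair $(x_v,t_v)$. Its value at $\lambda=\ord$ is $(\N\fc-\sigma_\fc)\zeta_S$.

Let $\chi$ be a character of finite order of $G_F$, with field $F(\chi)$, and let $V$ be an $F(\chi)$-frame. Apply the character $g\mapsto\chi(g)\exp(s\ell(g))$, with values in $\kk[[s]]$, to
\[\LL_{S,V}\cdot(\N\fc-\sigma_\fc)^{-1}\prod_{v\in S,\ \chi\text{ unramified at }v}(1-\sigma_v^{-1})^{-1}.\]
The result does not depend on $S$, by Proposition \ref{rules} a). For $\chi\ne1$ we can choose $S$ with $\chi_v\ne1$ for all $v\in S$, and for $\chi=1$ we can take $|S|=1$. So the pole at $s=0$ has order at most $\delta_\chi$. Let
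\[A_{\chi,V}\in\kk[x,t]\]
be the coefficient of $s^{-\delta_\chi}$. To obtain an Artin formalism for these polynomials, we realize the $\lambda_v$ by global characters.

\begin{lemma}\label{GW}
Let $V$ be an $F$-frame. There is a finite set $Q$ of non-constant ultraprimes, disjoint from $V$ and with $\lim\ell(\sigma_{q_n})\ne0$ for $q\in Q$, such that the following holds. For all $j,r$ and almost all $n$ there is a character
\[\eta_n\colon G_F\to1+(x,t)\subset(\Z/p^j)[x,t]/(x,t)^r,\]
unramified outside $V_n\cup Q_n$, with $\eta_n(\varphi_v)=1+x_v$ and $\eta_n(\tau_v)=1+t_v$.
\end{lemma}
\begin{proof}
Let $F'$ be generated by all $p$-power roots of elements of $F$. The group $G_F$ acts on $\Gal(F'/F(\mu_{p^\infty}))$ through $\kappa$, but trivially on the infinite group $\Gal(F^\dagger/F(\mu_{p^\infty}))$. So there is $h\in G_{F'}$ with $\ell(h)\neq0$.

Choose powers $m=m(n)\to\infty$ of $p$ that divide all $\N v_n-1$. Let $U$ be the finite group of all $\beta\in F^\times/m$ whose valuations outside $V_n$ are divisible by $m$. Put $N=F(\mu_m,U^{1/m})$. The decomposition group of $v_n$ in $N/F$ is generated by the images of two elements $g,g'\in G_{F_{v_n}}$. For each $v$, put into $Q_n$ two new primes of norm greater than $n$, whose Frobenius elements agree with $gh$ and $g'h$ on $N$ and on the $n$-th layer of $FK_\infty$. Then $\ell(\sigma_{q_n})\to\ell(h)$.

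An element of $U$ that is an $m$-th power at $Q_n$ is an $m$-th power at $V_n$. This says that $\prod_vF_{v_n}^\times/m$ injects into the Galois group of the maximal abelian extension of exponent $m$ unramified outside $V_n\cup Q_n$. A free $\Z/m$-module is injective, so it is a direct summand. The lemma follows.
\end{proof}

\begin{proposition}\label{artinA}
Let $M/F$ be finite Galois and $V$ an $M$-frame. Let $\chi_i,\chi_j'$ be linear characters of subgroups of $\Gal(M/F)$ with $\sum\Ind\chi_i=\sum\Ind\chi_j'$. Then $\prod A_{\chi_i,V}\doteq\prod A_{\chi'_j,V}$ on the diagonal. This holds for any choices of the primes $\fc$, so $A_{\chi,V}$ is independent of $\fc$ up to $\doteq$.
\end{proposition}
\begin{proof}
Take the identity of Corollary \ref{artin} for the set $S\cup V_n\cup Q_n$, and clear the denominators $\N\fc-\sigma_\fc$. Specialize $\psi$ to the product of $\eta_n$ and the tautological character of $\Gamma_F/p^j$. By Proposition \ref{rules} c), the terms of degree $|V|\sum_i\dim\Ind\chi_i$ give the same identity for the polynomials $\LL_{S\cup Q_n,V_n}$.

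Now pass to the limit in $n$ and $j$, and apply $\exp(s\ell)$. The Euler factors at $S\cup Q$ agree on both sides. They are non-zero in $\kk[[s]]$ by the choice of $Q$, so they cancel. Finally $\sum\delta_{\chi_i}=\sum\delta_{\chi_j'}$ by Frobenius reciprocity.
\end{proof}

\subsection{Choosing frames by Tchebotarev's theorem}
Let $M/F$ be finite Galois with group $\Delta$, and let $V$ be an $M$-frame. Put $\E_V=\Lim(\OO_{M,V_n}^\times\otimes\Z_p)\otimes\Q_p$. Let $M_\Sigma^0$ be the kernel of the trace $M_\Sigma\to\Q_p$. Since $\ell(\sigma_{v_n})\to0$, the logarithm maps $\E_V$ to $M_\Sigma^0$. Consider the $\Delta$-equivariant map
\[\Theta_V=(\log,(\lambda_v)_{w\mid v})\colon\E_V\to M_\Sigma^0\oplus\bigoplus_{w\mid V}\Q_p,\]
whose entries are polynomials in $x,t$. Its source and target are isomorphic $\Delta$-modules, by the unit theorem. For a linear character $\chi$ of $\Delta$, let $B_{\chi,V}\in\kk[x,t]$ be the determinant of $\Theta_V$ on the $\chi$-eigenspaces. Up to $\doteq$ it does not depend on $M$. It is linear in each pair $(x_v,t_v)$, and putting $\lambda_v=\ord_v$ gives $B_{\chi,V\setminus\{v\}}$.

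If $\chi$ is a character of a subgroup of $\Delta$, then $B_{\chi,V}$ on the diagonal is the determinant of $\Theta_V$ on $\Hom_\Delta(\Ind\chi,-)$. So the $B_{\chi,V}$ also satisfy the formula of Proposition \ref{artinA}.

Let $\mathcal G_n$ be the Galois group of the maximal abelian pro-$p$ extension of $M$ unramified outside $\Sigma\cup V_n$. The $V_n$-class numbers are bounded. So class field theory gives
\begin{equation}\label{Z}
Z_V:=\ker\bigl(\ell\colon(\Lim\mathcal G_n)\otimes\Q_p\to\Q_p\bigr)=\Bigl(M_\Sigma^0\oplus\bigoplus_{w\mid V}H_w\otimes\Q_p\Bigr)\Big/\E_V.
\end{equation}

\begin{lemma}\label{cheb}
Let $z\in Z_V$ and $\beta\in\Hom(\E_V,\Q_p)$. There is an $M$-frame $V\sqcup\{v_0\}$ and a prime $w_0\mid v_0$ of $M$ such that
\begin{itemize}
\item[i)] the Frobenius of $w_0$ in $Z_V$ lies in $\Q_p^\times z$;
\item[ii)] the $\tau$-coordinate of $\E_V\to H_{w_0}\otimes\Q_p$ lies in $\Q_p^\times\beta$.
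\end{itemize}
\end{lemma}
\begin{proof}
After scaling, $z$ and $\beta$ are limits of elements $z_n\in\mathcal G_n$ with $\ell(z_n)=0$ and $\beta_n\in\Hom(\OO_{M,V_n}^\times,\Z_p)$. The inertia groups above $\overline\Sigma$ have finite index in $\Gal(M^\dagger/MK_\infty)$ and map trivially to $\mathcal G_n$. So a fixed power of $z_n$ lifts to some $g_n\in G_{M^\dagger}$.

Choose a power $m$ of $p$ with $1+m\in\kappa(G_M)$. It kills $H^1(M^{\rm ab}/M,\mu_{p^n})$, which is the kernel of $M^\times/p^n\to M^{{\rm ab},\times}/p^n$. Moreover $\OO_{M,V_n}^\times/p^n$ injects into $M^\times/p^n$. So the image of the Kummer map
\[G_{M^{\rm ab}}\to\Hom(\OO_{M,V_n}^\times,\mu_{p^n})\]
contains all multiples of $m$. We can therefore change $g_n^m$ by an element of $G_{M^{\rm ab}}$ so that its Kummer homomorphism is $m\beta_n$, for a fixed basis of $\Z_p(1)$.

By Tchebotarev's theorem, choose a new prime $w_{0,n}$ of degree one with this Frobenius in the Kummer extension, in $\mathcal G_n/p^n$, and in the $n$-th field of a tower exhausting $M^\dagger$.
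\end{proof}

Call $V$ \emph{generic} for $M/F$ if $\det\Theta_V\ne0$ and the $B_{\chi,V}$, for the linear characters $\chi$ of $\Delta$, are irreducible and pairwise non-proportional.

\begin{proposition}\label{generic}
Every $M$-frame is contained in a generic one.
\end{proposition}
\begin{proof}
Add an ultraprime $v_0$ as in Lemma \ref{cheb}. Then $\E_{V\cup\{v_0\}}=\E_V\oplus\Q_p[\Delta]\varepsilon_0$, where $\varepsilon_0$ has divisor $w_0$. The image of $\varepsilon_0$ in the right side of \eqref{Z} is minus the Frobenius of $w_0$. Thus
\[\Theta_{V\cup\{v_0\}}=\begin{pmatrix}\Theta_V&\mathbf z\\t_0\boldsymbol\beta&x_0+t_0m\end{pmatrix}\]
for some endomorphism $m$ of $\Q_p[\Delta]$. Here $\mathbf z$ and $\boldsymbol\beta$ are, up to non-zero scalars, the $\Delta$-maps attached to a lift of $z$ and to $\beta$.

Suppose that $\Theta_V$ is not invertible over $\kk(x,t)$. Its kernel and cokernel are isomorphic $\Delta$-modules, and $Z_V$ spans the cokernel. So we can choose $z,\beta$ such that $\mathbf z\boldsymbol\beta$ induces a non-zero map from the kernel to the cokernel. The Schur complement is $\Theta_V-(t_0/x_0)\mathbf z\boldsymbol\beta+O((t_0/x_0)^2)$, so the corank drops. Repeating this, we may assume that $\det\Theta_V\ne0$ and $V\neq\emptyset$. Both properties persist when $V$ is enlarged.

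Make a linear change in each pair of variables, $\lambda_v=x_v\lambda_v'+t_v\lambda_v''$, so that $\Theta_V$ is invertible at $\lambda'$. Add one more ultraprime $v_0$, with $\lambda_0'=\ord$ and $\lambda_0''$ the $\tau$-coordinate. The kernel of $\log$ on the $\chi$-eigenspace of $\E_{V\cup\{v_0\}}$ has a basis $(\varepsilon_v^\chi)$ dual to $(\lambda_v')$. Therefore
\[B_{\chi,V\cup\{v_0\}}\doteq\det(x_v\delta_{vv'}+t_vm^\chi_{vv'}),\qquad m^\chi_{vv'}=\lambda_v''(\varepsilon^\chi_{v'}).\]
Let $v\in V$. Up to scalars independent of $\chi$, the entry $m_{v0}^\chi$ is a non-zero linear form in the $\chi$-component of $z$, and $m_{0v}^\chi=\beta(\varepsilon_v^\chi)$. So we can choose $z,\beta$ such that, for every $v$, the products $m_{v0}^\chi m_{0v}^\chi$ are non-zero and distinct for distinct $\chi$.

Put $\lambda=\lambda'$ outside $\{v,v_0\}$. The determinant becomes the bilinear form
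\[(x_v+t_vm^\chi_{vv})(x_0+t_0m^\chi_{00})-t_vt_0\,m_{v0}^\chi m_{0v}^\chi.\]
These forms are irreducible and pairwise non-proportional. A factorization of $B_{\chi,V\cup\{v_0\}}$ would distribute the pairs of variables among the factors. But we have just seen that every $v$ belongs to the same factor as $v_0$.
\end{proof}

\subsection{Separating the $\chi$-components}
Let $V$ be an $F$-frame, $v_1\notin\Sigma\cup\{\fc\}$ a prime, and $U_n=\{v_1\}\cup V_n$. Let $h$ be the $U_n$-class number, which is constant for almost all $n$. The ray class sequence modulo $\fc$ gives $h_{U_n,\fc}[\OO_{F,U_n}^\times:\mu(F)E_{U_n}]=(\N\fc-1)h/w_F$. So the limit of Proposition \ref{rules} e) is the class number formula
\begin{equation}\label{cnf}
\LL_{\{v_1\},V}(1;\lambda)=\text{unit}\cdot(\N\fc-1)\frac{h\cdot\vol}{w_F}\det\bigl(\log_i\varepsilon_m\mid\lambda_v(\varepsilon_m)\bigr).
\end{equation}
Here $(\varepsilon_m)$ is a basis of $\Lim(\OO_{F,U_n}^\times\otimes\Z_p)$ modulo torsion. The trace of the logarithm vanishes on $\E_V$, but not on a generator of a power of $v_1$. Hence
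\begin{equation}\label{trivial}
A_{1,V}\doteq B_{1,V}.
\end{equation}

\begin{theorem}\label{separation}
There is $a\in\widehat\Z^\times$ such that $A_{\chi,V}\doteq B_{\chi^a,V}$ for all $F$, all characters $\chi$ of $G_F$ of finite order, and all $F(\chi)$-frames $V$.
\end{theorem}
\begin{proof}
\emph{Step 1.} Let $L/F$ be finite abelian and $V$ generic for $L/F$. Proposition \ref{artinA} and \eqref{trivial} over $L$ give
\[\prod_\chi A_{\chi,V}\doteq\prod_\chi B_{\chi,V},\]
where $\chi$ runs over the characters of $\Gal(L/F)$. All factors have degree $|V|$. By unique factorization there is a unique permutation $\chi\mapsto\chi^*$ with $A_{\chi,V}\doteq B_{\chi^*,V}$. The same argument applies to the intermediate fields. So the permutation preserves every subgroup, and $\chi^*$ generates $\langle\chi\rangle$.

Putting $\lambda_v=\ord_v$ shows that the relation passes to subframes. Any two frames lie in a common generic one. Hence $\chi^*$ depends only on $\chi$, and $A_{\chi,V}\doteq B_{\chi^*,V}$ for every $F(\chi)$-frame.

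\emph{Step 2.} Let $F'/F$ be finite abelian and $\chi'=\chi|_{F'}$. Take a frame generic for $F'F(\chi)/F$, and restrict $A_{\chi',V}\doteq B_{\chi'^*,V}$ to the diagonal. The left side has the factor $B_{\chi^*,V}$. The right side is the product of the $B_{\xi,V}$ with $\xi|_{F'}=\chi'^*$. So $(\chi|_{F'})^*=\chi^*|_{F'}$.

\emph{Step 3.} Let $\chi_1,\dots,\chi_r$ be characters of $G_F$ of order dividing $m$. Choose $\chi_0$ of order $m$ with $\langle\chi_0\rangle\cap\langle\chi_1,\dots,\chi_r\rangle=1$, and write $\chi_0^*=\chi_0^b$. Over the field of $\chi_i\chi_0^{-1}$, the characters $\chi_i$ and $\chi_0$ agree, and $\chi_i$ keeps its order. Step 2 gives $\chi_i^*=\chi_i^b$. By compactness there is $a_F\in\widehat\Z^\times$ with $\chi^*=\chi^{a_F}$ for all $\chi$. By Step 2 again, $a_{F'}=a_F$ if $F'/F$ is abelian.

\emph{Step 4.} Let $M/F$ be finite Galois. By Artin's induction theorem, $n\cdot1=\sum_Cn_C\Ind_C1$ with $n>0$, where $C$ runs over the cyclic subgroups of $\Gal(M/F)$. By Step 3, $a_{M^C}=a_M$. Let $\chi$ be a character of $G_F$ of finite order, and $V$ generic for $MF(\chi)/F$. On the diagonal we obtain
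\[A_{\chi,V}^n\doteq\prod_CA_{\chi|_{M^C},V}^{n_C}\doteq\prod_CB_{\chi^{a_M}|_{M^C},V}^{n_C}\doteq B_{\chi^{a_M},V}^n.\]
All factors are non-zero because $\det\Theta_V\ne0$. Hence $a_F=a_M$. Taking $M$ Galois over $K$ gives $a_F=a_K$.
\end{proof}

\section{Fitting ideals and the main conjecture}
Fix decomposition groups $G_v\subset G_F$. Let $R$ be a compact Noetherian $\Z_p$-algebra, and $\psi\colon G_F\to R^\times$ a character unramified outside $S\cup\Sigma\cup V$. Here $V$ is a finite set of primes outside $S$ that do not divide $p$. Let $G_F$ act on finite $R$-modules $M$ through $\psi$.

Consider pairs $(c,(m_v)_{v\in S})$ of the following kind: $c\colon G_F\to M$ is a cocycle vanishing on the inertia groups outside $S\cup\Sigma\cup V$, and $c(g)=(g-1)m_v$ for $g\in G_v$. Let $\mathcal H(M)$ be the group of these pairs modulo the pairs coming from a single $m\in M$. This functor is left exact, and we define $Y_S^V(\psi)$ by
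\[\Hom_R(Y_S^V(\psi),M)=\mathcal H(M).\]
It is finitely generated, and its formation commutes with change of $R$. We omit $V$ if it is empty. For the tautological character with values in $\Lambda$ we obtain $Y_S$, and \eqref{XY} follows from Shapiro's lemma.

Normalize $m_{v_1}=0$ for one $v_1\in S$. Then each $g\in G_F$ defines an element $[g]\in Y_S^V(\psi)$, namely $c\mapsto c(g)$. If $\psi_v=1$, this gives a homomorphism $F_v^\times\to Y_S^V(\psi)$.

\begin{lemma}\label{presentation}
Let $R$ be finite, and suppose that $\psi_v=1$ and $\N v=1$ in $R$ for $v\in V$. If $Y_S(\psi)$ has $r$ generators, then $Y_S^V(\psi)$ has a presentation with $r+|V|$ generators and $r$ relations.
\end{lemma}
\begin{proof}
We may assume that $R$ is local, with residue field $k$. Let $T_0=\overline\Sigma\setminus S$ and $T=S\cup T_0\cup\Sigma\cup V$. Let $G_T$ be the Galois group of the maximal extension unramified outside $T$, and $I_v\subset G_v$ the inertia group. Then $\mathcal H(M)$ is the first cohomology group of the mapping fibre of
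\[C^\bullet(G_T,M)\oplus\bigoplus_{v\in T_0}C^\bullet(G_v/I_v,M)\to\bigoplus_{v\in S\cup T_0}C^\bullet(G_v,M).\]
Write $\mathcal H^i(M)$ for the cohomology of this fibre. We have $\mathcal H^0=0$ because $S\ne\emptyset$. Since $\Sigma\neq\emptyset$, Poitou--Tate duality shows that $H^2(G_T,M)$ surjects onto $\bigoplus_{v\in T\setminus\Sigma}H^2(G_v,M)$. So $\mathcal H^3=0$, and $\mathcal H^2(M)$ surjects onto $\bigoplus_{v\in V}H^2(G_v,M)\cong M^V$.

The global Euler characteristic cancels against the local ones at $\overline\Sigma$ (see \cite[Chapters VII and VIII]{NSW}). Hence $e:=\dim\mathcal H^1(k)=\dim\mathcal H^2(k)$. This is the minimal number of generators of $Y=Y_S^V(\psi)$, and $e\le r+|V|$.

Let $I$ be an injective hull of $k$. The minimal number of relations is the dimension of
\[\mathrm{Ext}^1_R(Y,k)=\mathrm{coker}\bigl(\mathcal H^1(I)\to\mathcal H^1(I/k)\bigr)=\ker\bigl(\mathcal H^2(k)\to\mathcal H^2(I)\bigr).\]
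This space lies in the kernel of $\mathcal H^2(k)\to k^V$, which has dimension $e-|V|$.
\end{proof}

Under the hypotheses of the lemma, the module
\[Y_S^V(\psi)[x,t]\big/(t_v\varphi_v-x_v\tau_v:v\in V)\]
has a square presentation. Its determinant $P_{S,V}(\psi)\in R[x,t]$ generates the Fitting ideal and is well defined up to $R^\times$.

Now let $(\F/F,S)$ be admissible and $V$ an $\F$-frame. By compactness, $Y_S^V=\Lim Y_S^{V_n}$ has a presentation of the same shape over $\Lambda$. We obtain $P_{S,V}\in\Lambda[x,t]$. Its value at $\lambda=\ord$ is a generator $f_S$ of $\Fitt(Y_S)$.

\begin{lemma}\label{rulesP}
\begin{itemize}
\item[a)] Adding an unramified prime $q$ to $S$ multiplies $P_{S,V}$ by $\sigma_q-1$, up to a unit.
\item[b)] If $\chi$ is a character of $G$ of finite order with $\chi(D_v)\ne1$ for all $v\in S$, then $\chi(P_{S,V})\doteq B_{\chi,V}$.
\item[c)] In the situation of Lemma \ref{presentation}, let $\tilde R=R[x,t]/J^{|V|+1}$ with $J=(x,t)$. Let $\tilde\psi\equiv\psi\bmod J$ be unramified outside $S\cup\Sigma\cup V$, with $\tilde\psi(\varphi_v)=1+x_v$ and $\tilde\psi(\tau_v)=1+t_v$. Then $\Fitt(Y_{S\cup V}(\tilde\psi))=P_{S,V}(\psi)\tilde R$.
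\end{itemize}
\end{lemma}
\begin{proof}
a) One adds a generator $e_q$ and the relation $[\sigma_q]=(\sigma_q-1)e_q$.

b) Let $M=F(\chi)$. Choose $g_v\in D_v$ with $\chi(g_v)\ne1$. As in \eqref{XY}, the kernel and cokernel of $\mathcal G_n\to Y_S^{V_n}\otimes_\Lambda\Z_p[\Delta]$ are killed by $\prod_{v\in S}(g_v-1)$. So $Y_S^V\otimes_\chi\kk=Z_V\otimes_\chi\kk$. The presentation \eqref{Z} gives the claim.

c) The module $Y_{S\cup V}(\tilde\psi)$ arises from $Y_S^V(\tilde\psi)$ by adding generators $e_v$ for $v\in V$, with the relations $[\varphi_v]=x_ve_v$ and $[\tau_v]=t_ve_v$. Here $\varphi_v,\tau_v$ are lifted to $G_v$. Present $Y_S^V(\tilde\psi)$ by lifting the presentation of Lemma \ref{presentation} and adding further relations with entries in $J$. The $|V|$ columns of the $e_v$ have entries in $J$. So a maximal minor involving one of the further relations lies in $J^{|V|+1}=0$. The one remaining minor is $\pm P_{S,V}(\psi)$.
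\end{proof}

The next lemma is the usual choice of Kolyvagin primes; compare \cite{MR}.

\begin{lemma}\label{kolyvagin}
Suppose that $\F\supset F^\dagger$. Let $\fq$ be a non-maximal prime of $\Lambda$, and $\psi\colon G\to(\Lambda/\fq)^\times$ the induced character. Assume that $\psi_v\ne1$ for $v\in S$ and $\psi_v\ne\kappa_v$ for $v\in\Sigma$. Then $P_{S,V}\not\equiv0\bmod\fq$ for some $\F$-frame $V$.
\end{lemma}
\begin{proof}
The primes of dimension one are dense in $\Spec\Lambda/\fq$. So we may assume that $\Lambda/\fq$ is an order in a local field $k$. Put $T=S\cup\Sigma$. Let $\mathrm{Sel}\subset H^1(G_T,k(\psi))$ consist of the classes trivial at $S$. It is dual to $Y_S\otimes k$. Let $\mathrm{Sel}^*\subset H^1(G_T,k(\kappa\psi^{-1}))$ consist of the classes trivial at $\Sigma$. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} and our assumptions give
\[\dim\mathrm{Sel}-\dim\mathrm{Sel}^*=\sum_{v\in\Sigma}[F_v:\Q_p]-d=0.\]

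The characters $\psi$ and $\kappa\psi^{-1}$ of $G$ are non-trivial. So both spaces embed in $\Hom(G_\F,k)$. A group is not the union of two proper subgroups. Hence we can inductively find $g_1,\dots,g_s\in G_\F$ that form a basis of the dual of each of the two spaces. Choose distinct ultraprimes $v_i$ whose Frobenius elements converge to $g_i$ in $G_T$. They form an $\F$-frame $V$.

Let $b\in\mathrm{Sel}^*$, scaled to be integral and locally trivial at $\Sigma$. Apply global reciprocity to the cup products of $b$ with the cocycles $c$ defining $Y_S^{V_n}$. Only the primes of $V_n$ contribute. In the limit we obtain $\sum_iu_ib(g_i)\tau_{v_i}=0$ in $Y_S^V\otimes k$, with units $u_i$ independent of $b$. So all $\tau_{v_i}$ vanish there. Hence $Y_S^V\otimes k=Y_S\otimes k$, which has the basis $(\varphi_{v_i})$. Thus $P_{S,V}$ is non-zero in $k$ at $x=0$, $t=1$.
\end{proof}

\subsection{Comparing the two sides}
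Let $a$ be as in Theorem \ref{separation}.

\begin{proposition}\label{divisibility}
Suppose that $\F\supset F^\dagger$. Then $\zeta_S=uf_S^{[a]}$ with $u\in\D[[G]]$. For every $\F$-frame $V$,
\begin{equation}\label{identity}
\LL_{S,V}=(\N\fc-\sigma_\fc)\,u\,P_{S,V}^{[a]}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\chi$ be a character of $G$ of finite order that is non-trivial on all $D_v$, $v\in S$. Theorem \ref{separation} and Lemma \ref{rulesP} b) give $\chi(\LL_{S,V})\doteq\chi(P_{S,V}^{[a]})$. Comparing with the values at $\lambda=\ord$, we see that
\begin{equation}\label{cross}
\LL_{S,V}\,f_S^{[a]}=(\N\fc-\sigma_\fc)\,\zeta_S\,P_{S,V}^{[a]}
\end{equation}
holds after applying $\chi$. Choose $g_v\in D_v$ of infinite order. After multiplication by the non-zero-divisor $\prod_{v\in S}(g_v-1)$, the equation holds at all characters of finite order. Hence \eqref{cross} holds over $\Lambda^\sharp=\D^\sharp[[G]]$.

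Let $\fq$ be a prime of $\Lambda^\sharp$ of height at most one. For $v\mid p$ the group $D_v$ has rank at least $2$. So neither $\fq$ nor $\fq^{[1/a]}$ contains all $g-\kappa(g)$, or all $g-1$, with $g\in D_v$. In particular, by Tchebotarev's theorem, $\N\fc-\sigma_\fc\notin\fq$ for some $\fc$. Let $S_\fq$ be the set of $v\in S$ with $D_v\subset1+\fq$.

Suppose that $S_\fq=\emptyset$. Lemma \ref{kolyvagin} gives a frame with $P_{S,V}^{[a]}\not\equiv0\bmod\fq$. Then \eqref{cross} shows that $\zeta_S\in f_S^{[a]}\Lambda^\sharp_\fq$. This applies to all minimal primes. So $f_S$ is not a zero divisor, $u=\zeta_S/f_S^{[a]}$ is defined, and \eqref{identity} holds.

Suppose that $S_\fq\ne\emptyset$. The primes of $S_\fq$ do not divide $p$, so their inertia groups generate a finite group $I$. Moreover $p\notin\fq$, because $D_v$ has rank at least one. Hence $\Lambda_\fq^\sharp$ is a localization of $\D^\sharp[[G/I]]$. Replace $(\F,S)$ by $(\F^I,S\setminus S_\fq)$. By Proposition \ref{rules} a) and Lemma \ref{rulesP} a), this changes $u$ by the units $(1-\sigma_v^{-1})/(\sigma_v^a-1)$. We are then in the first case.

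Thus $u\in\Lambda^\sharp_\fq$ for all $\fq$ of height one. Since $\Lambda^\sharp$ is Cohen--Macaulay, $u\in\Lambda^\sharp$. By faithful flatness, $u\in\D[[G]]$.
\end{proof}

\begin{proposition}\label{unit}
The element $u$ is a unit.
\end{proposition}
\begin{proof}
We first show that its value $u(1)$ at the trivial character is a unit. For this we may take $\F=F^\dagger$. Let $v_1\in S$. Project \eqref{identity} to $\Gamma_F$, cancel the Euler factors at $S\setminus\{v_1\}$, and evaluate at the trivial character. This gives
\begin{equation}\label{atone}
\LL_{\{v_1\},V}(1;\lambda)=\text{unit}\cdot(\N\fc-1)\,u(1)\,P_{\{v_1\},V}(1;\lambda).
\end{equation}
By Proposition \ref{generic} we can choose $V$ and surjections $\lambda_v\colon H_v\to\Z_p$ for which the determinant $\det$ in \eqref{cnf} is non-zero.

Let $U_\Sigma\subset\OO_\Sigma^\times$ be the group of principal units. Class field theory gives an exact sequence
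\[\Lim(\OO_{F,U_n}^\times\otimes\Z_p)\to U_\Sigma\times\prod_{v\in V}H_v\to Y_{\{v_1\}}^V(1)\to C\to0,\]
where $|C|$ is the $p$-part of $h$. Up to a unit, $P_{\{v_1\},V}(1;\lambda)$ is the order of the quotient of $Y_{\{v_1\}}^V(1)$ by the kernels of the $\lambda_v$. This order is $|C|$ times the index of the image of the first term in $U_\Sigma\times\Z_p^V$. The logarithm locally preserves the additive Haar measure, and the volume of $U_\Sigma$ is $\vol$ up to a unit. So the index is $\vol\cdot\det/w_F$ up to a unit. Comparing \eqref{cnf} with \eqref{atone} shows that $u(1)$ is a unit.

For general $\F$, choose a finite subextension $L/F$ such that $\Gal(\F/L)$ is pro-$p$. Let $\psi$ be the tautological character of $\Gamma_F$, and let $\chi$ run over the characters of $\Delta=\Gal(L/F)$. By Corollary \ref{artin}, $\prod_\chi(\chi\psi)(\zeta_{F,S})$ equals $\psi(\zeta_{L,S})$ up to a unit. The same holds for $f_S$. Indeed, by Shapiro's lemma $Y_{L,S}(\psi)$ is $Y_{F,S}\otimes_\Lambda\Z_p[[\Gamma_F]][\Delta]$, regarded as a $\Z_p[[\Gamma_F]]$-module.

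The map $\chi\mapsto\chi^a$ permutes the characters of $\Delta$. So $\prod_\chi\chi(u_F)$ equals $u_L(1)$ up to a unit. Each factor is integral, hence a unit. Every maximal ideal of $\D[[G]]$ contains the kernel of some $\chi$. So $u$ is a unit.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{equivariant} i) and ii)]
For $\F\supset F^\dagger$, part i) is Propositions \ref{divisibility} and \ref{unit}. In general, apply this to $(\F^\dagger,S\cup\overline\Sigma)$ and project to $G$. The additional Euler factors are not zero divisors, and they cancel.

For ii), take a quadratic character $\chi$ of $G_K$ with $\chi_v=1$ for all $v\in\Sigma$. Put $\F=K(\chi)^\dagger$ and $\psi=\kappa\chi$, and choose $\fc$ with $\chi(\fc)=-1$. Then $\psi(\N\fc-\sigma_\fc)\neq0$. By Proposition \ref{rules} d), $\psi(\LL_{S,V})=0$ for every frame $V$. So \eqref{identity} gives $\psi^a(P_{S,V})=0$ for every $V$. The character $\psi^a$ has infinite order on each $D_v$. By Lemma \ref{kolyvagin} we must therefore have $\kappa_v^a=\kappa_v$ for some $v\in\Sigma$. Hence the $p$-component of $a$ is $1$.
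\end{proof}

Now let $\F=L_\infty$. The completions of $L_\infty$ at $S$ have no unramified $p$-extensions, so $X_S=X$. The last two terms of \eqref{XY} are finitely generated over $\Z_p$. So $X_\chi$ and $(Y_S)_\chi$ agree at the height one prime containing $p$. At the other primes, taking $\chi$-quotients is exact. Since $\chi(f_S)\ne0$ by i), the module $X_\chi$ is torsion, and
\begin{equation}\label{char}
\Char(X_\chi)=\Bigl((\gamma-1)^{\delta_\chi}\chi(f_S)\prod_{v\in S,\ \chi\text{ unramified at }v}\chi(\sigma_v-1)^{-1}\Bigr).
\end{equation}

\begin{proof}[Proof of Corollary \ref{CM}]
All $X_\chi$ are torsion, so $X$ is torsion. If $\chi$ has $p$-power order, then $\chi(f_S^{[a]})=\chi(f_S)$ by ii). Now compare \eqref{char} with Definition \ref{def:L}, using i).
\end{proof}

For the last step we need the classical case.

\begin{theorem}\label{classical}
Let $F=K$ be imaginary quadratic and $L/K$ finite abelian. Then $X$ is finitely generated over $\Z_p$. For every $\chi$, the ideal $\Char(X_\chi)$ divides $p^mL_\Sigma(\chi)$ for some $m$.
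\end{theorem}
\begin{proof}
The first claim is due to Gillard \cite{Gi} for $p\ge5$ and to Oukhaba and Vigui\'e \cite{OV} for $p=2,3$; see also \cite{CM}. By \cite[Theorem 1.1]{Vi}, the characteristic ideal of the $\chi$-quotient of the class group module divides that of global units modulo elliptic units, up to a power of $p$. By class field theory the same holds for $X$ and semi-local units modulo elliptic units. The characteristic ideal of the latter is generated by the $p$-adic $L$-function \cite[III.1.10]{dS}. For $p=2$ these facts are also proved in \cite{Mu}. The measure used there is $\zeta_S$ up to a unit, by Theorem \ref{interpolation} and \cite[II.4.12]{dS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equivariant} iii) and of Theorem \ref{main}]
Let $F=K$ and $\F=L_\infty$. By Theorem \ref{classical} and \eqref{char}, every $\chi(f_S)$ has $\mu$-invariant zero and divides $\chi(\zeta_S)$. By i) and ii), $\chi(\zeta_S)$ is $\chi^a(f_S)$ up to a unit. Going round the finite orbit of $\chi$ under $\chi\mapsto\chi^a$, we find that all these divisibilities are equalities.

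Apply the Weierstrass preparation theorem over the local factors of $\Z_p[H]$ to $f_S$ and to $f_S^{[a]}$. The two distinguished polynomials agree under every $\chi$, so they are equal. Hence
\begin{equation}\label{overK}
(\zeta_S)=(f_S)\quad\text{for all admissible pairs }(L_\infty/K,S).
\end{equation}

Given $m>1$, choose a character $\chi$ of $G_K$ of order $m$ that is ramified at some prime outside $\Sigma$. Let $S$ be the set of these primes and $L=K(\chi)$. Let $V$ be generic for $L/K$, and let $Q$ and $\eta_n$ be as in Lemma \ref{GW}. Let $\psi$ be the tautological character with values in a finite quotient of $\Z_p[[\Gal(L_\infty/K)]]$.

Apply $\psi\eta_n$ to \eqref{overK}, taken for the compositum of $L_\infty$ with the field of $\eta_n$ and for the set $S\cup V_n\cup Q_n$. By Proposition \ref{rules} c) and Lemma \ref{rulesP} c), the polynomial $\LL_{S\cup Q_n,V_n}(\psi)$ is a scalar multiple of $P_{S\cup Q_n,V_n}(\psi)$. So all $2\times2$ minors of their two coefficient vectors vanish. Pass to the limit and cancel the Euler factors at $Q$, which are not zero divisors. Then the same is true of $\LL_{S,V}$ and $P_{S,V}$. Applying $\chi$ gives
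\[B_{\chi^a,V}\doteq A_{\chi,V}\doteq B_{\chi,V}.\]
As $V$ is generic, $\chi^a=\chi$. Thus $a\equiv1\bmod m$ for all $m$, which proves iii).

Theorem \ref{main} now follows, for every $F$, from i), \eqref{char} and Definition \ref{def:L}.
\end{proof}

\end{document}
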